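\documentclass[10pt,leqno]{article}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\h}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Oo}{\mathfrak O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Ch}{{\rm Ch}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\Or}{{\rm O}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\Ind}{{\rm Ind}}
\newenvironment{stmt}[1]{\par\medskip\noindent{\bf #1} \, \it}{\par\medskip}

\title{Zero-cycles of CM points on Hilbert modular surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\tableofcontents

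\addcontentsline{toc}{section}{Introduction}
\section*{Introduction}

Let $K$ be a real quadratic field with discriminant $D$, ring of integers $\Oo$, conjugation $a\mapsto a'$ and quadratic character $\chi$. Fix a fractional ideal $\fa$ and a square-free ideal $\fn\subset\Oo$, and let $\Gamma$ be the subgroup of $\SL(2,K)$ preserving both $\Oo\oplus\fa$ and $\Oo\oplus\fa\fn$. It acts on the square of the upper half plane $\h$, with quotient the {\it Hilbert modular surface} $X=\Gamma\backslash\h^2$. Write $X^\ast$ for the Baily--Borel compactification and $Y$ for the minimal resolution of $X^\ast$. All three surfaces are defined over $\Q$, and the Albanese variety of $Y$ is trivial. For $\fn=\Oo$ we get the classical surfaces of Hirzebruch, which are of general type with $p_g>0$ for all but finitely many $D$ ([vdG1]).

When $p_g>0$, the Chow group $\CH_0(Y_\C)$ of zero-cycles is infinite dimensional, by Mumford's theorem ([Mu]). Over a number field the {\it conjecture of Beilinson and Bloch} predicts the opposite extreme: every zero-cycle of degree $0$ on $Y$ should be torsion. The natural points on which to test this are the CM points. Call a point of $X$ {\it biquadratic} if it has complex multiplication by a field $K(\sqrt{-d})$, with $d$ a positive rational number. These points are Zariski dense, and they include all the points where Hirzebruch--Zagier curves ([HZ]) cross. Our aim is to prove the conjecture for the cycles over $\Q$ supported on them.

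Let $N$ be the product of the rational primes $p$ such that every prime of $K$ above $p$ divides $\fn$. Consider the condition
$$
\hbox{$K$ has narrow class number $1$, \ or \ $X_0(N)$ has genus $0$.}\leqno({\rm H})
$$
It holds for {\it every} $K$ and $\fa$ when $\fn=\Oo$, and for {\it every} square-free $\fn$ when $K$ is, say, $\Q(\sqrt2)$ or $\Q(\sqrt5)$. We will see that all the points of $Y$ above the cusps have the same class $o$ in $\CH_0(Y_{\Qb})$.

\begin{stmt}{Theorem A}
Assume {\rm (H)}. Let $P$ be a closed point of the $\Q$-variety $Y$ lying above a biquadratic point of $X$. Then
$$
[P]\,=\,\deg(P)\,o\qquad\hbox{in}\quad \CH_0(Y_{\Qb}).
$$
In particular, every zero-cycle of degree $0$ supported on such points is torsion in $\CH_0(Y)$.
\end{stmt}

This has two consequences. The first is an analogue of the theorem of Beauville and Voisin on K3 surfaces ([BV]). The second concerns points without complex multiplication.

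\begin{stmt}{Theorem B}
Assume {\rm (H)}.
\begin{enumerate}
\item[(i)] Suppose that $\Gamma$ has no element of order $5$, which is automatic for $D\ne5$. Then $c_2(Y)$, and the product $D_1\cdot D_2$ of any two divisors on $Y$ defined over $\Q$, are multiples of $o$ in $\CH_0(Y_{\Qb})$.
\item[(ii)] Let $j:X_0(M)\to X^\ast$ be a morphism over $\Q$ given by $z\mapsto(gz,g'z)$, where $g\in\GL(2,K)$ has totally positive determinant. Suppose that every newform of weight $2$, trivial character and level dividing $M$ has analytic rank at most $1$. Then $[P]=\deg(P)\,o$ for every closed point $P$ of $Y$ above the image of $j$.
\end{enumerate}
\end{stmt}

We do not prove the conjecture for all zero-cycles on $Y$; see Remark 9.1 for what is left out. The proof uses Arthur's classification of the discrete spectrum of $\Sp(4)$ ([Ar], with the complements in [AGIKMS]), and so inherits the dependence of that work on the twisted weighted fundamental lemma.

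\medskip

The closest earlier results come from Kudla's theory of special cycles ([Ku1]). Relations among CM points on a single curve are provided by the theorem of Gross, Kohnen and Zagier ([GKZ]) and its extension by Borcherds ([Bo]). Building on these and on the thesis of W.~Zhang ([Zh], see also [YZZ]), Bruinier and Raum showed that the special zero-cycles attached to a lattice are the coefficients of a Siegel modular form with values in the Chow group ([BR], see also [HM]). Hence, {\it for each fixed lattice}, they span a space of finite dimension. This does not determine the dimension. Nor does it bound the rank of the group generated by all the closed biquadratic points, since the lattice must be refined in order to separate them. Theorem A says that this rank is $1$. On products of elliptic curves, particular relations predicted by the conjecture have been found by Prasanna and Srinivas, using Heegner points, and by Love and Gazaki--Love; see [Lo] and [GL].

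The principle of the proof is that a non-trivial class would produce a cusp form $\sigma$ on $\Sp(4)$ whose local components come, by theta correspondence, from quaternary quadratic spaces which do not fit together into a space over $\Q$. Such {\it incoherent} collections were introduced by Kudla ([Ku2]), and the vanishing of Chow classes for representation theoretic reasons has been exploited by Qiu and Zhang ([QZ]). On the other hand, by Kudla, Rallis and Soudry, a pole of the degree $5$ function $L(s,\sigma\otimes\chi)$ at $s=1$ or $s=2$ forces the local spaces to fit together. There are three obstacles on the way to a contradiction.

The {\it first} is that the generating series has singular coefficients. We remove them by using the work of Harder, Langlands and Rapoport on divisors ([HLR]).

The {\it second}, and the main one, is that the Hecke module generated by a zero-cycle is not known to be automorphic, because cohomology sees only the degree. So there is no Hilbert modular form in terms of which to factor $L(s,\sigma\otimes\chi)$, and no evident pole. We look for the pole instead in an identity between two Euler products of degree $16$, which reflects the shape of $\sigma$ at the primes inert in $K$.

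The {\it third} is that this identity leaves one other possibility, namely that $\sigma$ is built from a character of $K$ and the adjoint of an elliptic newform of weight $2$. A study of the ramification at every prime, including the divisors of $D$, shows that the character is unramified and that the level of the newform divides $N$. This is where (H) comes in.

\section{The conjecture of Beilinson and Bloch}

We begin with the statement for regular surfaces ([Be], [Bl]).

\begin{stmt}{Conjecture 1.1}
Let $Z$ be a smooth, projective, geometrically connected surface over a number field, with trivial Albanese variety. Then the degree map $\CH_0(Z)\otimes\Q\to\Q$ is an isomorphism.
\end{stmt}

For any variety $Z$ over $\Q$ put
$$
\Ch^i(Z)\,=\,\CH^i(Z_\C)\otimes\Q.\leqno(1.2)
$$
The kernel of $\CH_0(Y)\to\CH_0(Y_{\Qb})$ is torsion, and $\CH_0(Y_{\Qb})$ injects into $\CH_0(Y_\C)$. The last group is torsion-free by Roitman's theorem ([Ro]). So it suffices to prove the identities of Theorems A and B in $\Ch^2(Y)$. The fibres of $Y_\C\to X^\ast_\C$ are points or connected unions of rational curves, and therefore
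$$
\Ch^2(Y)\,\simeq\,\Ch^2(X^\ast).\leqno(1.3)
$$
Finally, if $Z$ is the quotient of a smooth variety $Z'$ by a finite group, we identify $\Ch^\ast(Z)$ with the ring of invariants in $\Ch^\ast(Z')$. This defines intersection products on $X$.

\section{Hilbert modular surfaces and quadratic forms}

Put
$$
V=\{x\in M_2(K)\mid {}^tx=x'\},\qquad Q(x)=\det x.\leqno(2.1)
$$
This is a quadratic space over $\Q$ of signature $(2,2)$ and discriminant character $\chi$. Let $G$ be the subgroup of $R_{K/\Q}\GL(2)$ consisting of the elements with determinant in $\mathbb G_m$. The action $x\mapsto gx\,{}^tg'/\det g$ identifies $G$ with ${\rm GSpin}(V)$. The space $\DD$ of oriented negative planes in $V_\R$ is the union of $\h^2$ and its complex conjugate; we write $\bar z$ for the plane $z$ with the opposite orientation.

For a compact open subgroup $C$ of $G(\A_f)$, let $X_C$ be the Shimura variety over $\Q$ with
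$$
X_C(\C)=G(\Q)\backslash\DD\times G(\A_f)/C.
$$
Our surface $X$ is $X_U$, where $U=\prod_pU_p$ is the stabilizer of the completions of $\Oo\oplus\fa$ and $\Oo\oplus\fa\fn$. The space
$$
\Ch^i(X_\infty)=\varinjlim_C\,\Ch^i(X_C)\otimes\C\leqno(2.2)
$$
is a smooth $G(\A_f)$-module, and the transition maps are injective.

If $x$ is a vector or a pair of vectors in $V$ spanning a positive definite subspace, let $\DD_x$ be the set of planes orthogonal to $x$, and $G_x$ the stabilizer of $x$. For a single vector, the irreducible components of the images of the sets $\DD_x\times\{g\}$ are the {\it special curves}. Some of them are compact. We reserve the name {\it modular curves} for the special curves which are given, on a component of $X_C(\C)$, by $z\mapsto(gz,g'z)$ with $g\in\GL(2,K)$ of totally positive determinant. Their normalizations are quotients of $\h$ by groups commensurable with $\SL(2,\Z)$ and containing a principal congruence subgroup.

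\begin{stmt}{Lemma 2.3}
A point $[z,g]$ of $X$ is biquadratic iff the plane $z$ is defined over $\Q$. In that case let $x\in V^2$ be a basis of $z^\perp$. Then the conjugates of $[z,g]$ over $\Q$ are the points $[z,tg]$ and $[\bar z,tg]$ with $t\in G_x(\A_f)$.
\end{stmt}

{\it Proof}. \, A pair of rotations with angles $\theta_1,\theta_2$ fixing $z$ acts on the planes $z$ and $z^\perp$ through the angles $\theta_1+\theta_2$ and $\theta_1-\theta_2$. If the point is biquadratic, it is fixed by an element $\sqrt{-d}$ of $G(\Q)$, whose angles are $\pm\pi/2$. This element acts on $V$ as an involution with eigenspaces $z$ and $z^\perp$, so $z$ is rational. Conversely, if $z$ is rational, then $G_x={\rm GSpin}(z)$ is the multiplicative group of an imaginary quadratic field $E$, and the point has complex multiplication by $KE$.

The reflex norm for this torus is an isomorphism. So by the reciprocity law the conjugates of $[z,g]$ over $E$ are all the $[z,tg]$. Complex conjugation reverses the complex structure on the underlying abelian surface and keeps its level structure, so it sends $[z,g]$ to $[\bar z,g]$. \qed

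\medskip

For $C$ neat, $X_C$ carries a polarized abelian surface. Over $\C$ its Hodge bundle splits under $K$ into two line bundles. We denote their classes by $\omega_1,\omega_2$, and put $\omega=\omega_1+\omega_2$.

\section{Special cycles and their generating series}

Let $d\in\{1,2\}$, and let $\varphi$ be a function in the Schwartz space $\Sc(V(\A_f)^d)$, invariant under a neat $C$. Let $T$ be a positive definite $d\times d$ matrix which is the moment matrix of some $x\in V^d$. Following [Ku1], put
$$
Z(T,\varphi)=\sum_{g\in G_x(\A_f)\backslash G(\A_f)/C}\varphi(g^{-1}x)\,Z(x,g),\leqno(3.1)
$$
where $Z(x,g)$ is the direct image in $X_C$, under $(z,h)\mapsto(z,hg)$, of
$$
G_x(\Q)\backslash\DD_x\times G_x(\A_f)/(G_x(\A_f)\cap gCg^{-1}).
$$
Each $Z(x,g)$ is a cycle of codimension $d$ defined over $\Q$. If there is no such $x$, then $Z(T,\varphi)=0$. For singular $T\geq0$ we need only know the following: $Z(0,\varphi)=\varphi(0)(-\omega)^d$, and if $d=2$ and $T$ has rank $1$, then $Z(T,\varphi)$ is the product of $\omega$ with a linear combination of divisors $Z(x,g)$. For each $T$ we obtain a $G(\A_f)$-equivariant map $\varphi\mapsto Z(T,\varphi)$ with values in $\Ch^d(X_\infty)$.

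All Weil representations will be formed with the character of $\A/\Q$ whose real component is $t\mapsto e^{2\pi it}$. Let $\mathcal M_d$ be the space of holomorphic Siegel modular forms of degree $d$, weight $2$ and arbitrary congruence level. It is a smooth representation of $\Sp(2d,\A_f)$.

\begin{stmt}{Theorem 3.2}
{\rm ([Bo], [Zh], [BR]; see [HM], Theorem A)} For every linear form $\ell$ on $\Ch^d(X_\infty)$, the formula
$$
F_\ell(\varphi)(\tau)=\sum_{T\ge0}\ell(Z(T,\varphi))\,e^{2\pi i\,{\rm tr}(T\tau)}
$$
defines an $\Sp(2d,\A_f)$-equivariant map $F_\ell$ from the Weil representation $\Sc(V(\A_f)^d)$ to $\mathcal M_d$.
\end{stmt}

The references state the equivariance under $\Sp(2d,\Z)$, for the functions attached to an arbitrary lattice; every $\varphi$ is a combination of these. Equivariance under the rational Siegel parabolic subgroup is immediate from the definition of the cycles. The two groups generate $\Sp(2d,\Q)$, which is dense in $\Sp(2d,\A_f)$.

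\section{The cusps and the singular coefficients}

\begin{stmt}{Lemma 4.1}
All the cusps have the same class $o$ in $\Ch^2(X^\ast)$. Hence $\Ch^2(X)=\Ch^2(X^\ast)/\Q\,o$.
\end{stmt}

{\it Proof}. \, Given $\alpha\ne\beta$ in $\mathbb P^1(K)$, choose $g\in\GL(2,K)$ with $g\infty=\alpha$ and $g0=\beta$. After multiplying $g$ on the right by a diagonal matrix, we may assume that $\det g$ is totally positive. The closure of the corresponding modular curve passes through both cusps, and the Manin--Drinfeld theorem on that curve gives the first assertion. The second follows from the localization sequence. \qed

\medskip

We recall the description of divisors over abelian fields. It is proved in cohomology, but since the irregularity is zero it holds for $\Q$-linear equivalence.

\begin{stmt}{Theorem 4.2}
{\rm ([HLR])} The class in $\Ch^1(X_C)$ of a divisor defined over an abelian extension of $\Q$ is, on each component, a rational linear combination of $\omega_1$, $\omega_2$ and classes of modular curves.
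\end{stmt}

\begin{stmt}{Proposition 4.3}
Let $C$ be neat. The product of $\omega_i$ with $\omega_j$, or with any modular curve, is zero in $\Ch^2(X_C)$. Consequently $Z(T,\varphi)=0$ for all singular $2\times2$ matrices $T$ and all $\varphi$.
\end{stmt}

{\it Proof}. \, On a modular curve $\omega_i$ restricts to the usual Hodge class. This is torsion on the open curve, because the discriminant form $\Delta$ has no zeros in $\h$.

By [vdG2], the Hodge bundle $\mathbb E$ of a polarized abelian scheme satisfies $c(\mathbb E)c(\mathbb E^\vee)=1$ and $c_{\rm top}(\mathbb E)=0$ in the rational Chow ring. Thus
$$
\omega_1^2+\omega_2^2=0,\qquad\omega_1\omega_2=0.\leqno(4.4)
$$
Next, $\omega$ lies in the span of the special curves in $\Ch^1(X_\infty)$. Indeed, if $\ell$ kills them all, then $F_\ell(\varphi)$ is the constant $-\varphi(0)\ell(\omega)$, and a constant of weight $2$ is zero. On a special curve $\omega_1-\omega_2$ is torsion, since the two homogeneous line bundles have the same isotropy character on $\DD_x$. So $\omega_1^2-\omega_2^2=\omega(\omega_1-\omega_2)=0$. With (4.4) this gives $\omega_1^2=\omega_2^2=0$.

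The divisors $Z(x,g)$ are defined over $\Q$. By Theorem 4.2 and what has just been shown, their products with $\omega$ vanish, as does $\omega^2$. \qed

\section{From a point to a cusp form on $\Sp(4)$}

Let $\sigma_\infty$ be the irreducible unitary lowest weight representation of $\Sp(4,\R)$ of scalar weight $2$. It is the theta lift of the trivial representation of $\Or(4,0)$ ([KV]). Its infinitesimal character has the eigenvalues
$$
\{1,0,0,0,-1\}\leqno(5.1)
$$
in the standard representation of the dual group $\SO(5,\C)$.

\begin{stmt}{Proposition 5.2}
Suppose that some closed biquadratic point $P$ of $X$ has non-zero class in $\Ch^2(X)$. Then there is a cuspidal automorphic representation $\sigma=\sigma_\infty\otimes(\otimes_p\sigma_p)$ of $\Sp(4,\A)$ with the following property: for every prime $p$ there is a non-zero, $U_p$-invariant, $\Sp(4,\Q_p)$-equivariant map $\Sc(V_p^2)\to\sigma_p$.
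\end{stmt}

{\it Proof}. \, Let $[z,g]$ be a geometric point of $P$, let $x$ be a basis of $z^\perp$, and let $T_0$ be its moment matrix. By Witt's theorem, the set $\Omega$ of pairs in $V(\A_f)^2$ with moment matrix $T_0$ is a single orbit of $G(\A_f)$, in which $Ug^{-1}x$ is compact and open. Choose a $U$-invariant Schwartz function $\varphi_0$ whose restriction to $\Omega$ is the characteristic function of $Ug^{-1}x$.

By (3.1), $Z(T_0,\varphi_0)$ is the pull-back of a non-zero effective $\Q$-cycle on $X$, defined over $\Q$ and supported on the points $[z,tg]$ and $[\bar z,tg]$ with $t\in G_x(\A_f)$. By Lemma 2.3 this cycle is a positive multiple of $P$. So $Z(T_0,\varphi_0)$ is a non-zero $U$-fixed vector of $\Ch^2(X_\infty)$. Choose a linear form $\ell$ which does not vanish on it. After composing with the projector onto the $U$-fixed vectors, we may take $\ell$ to be $U$-invariant.

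The map $F_\ell$ is then non-zero and $U$-invariant. Its image is stable under $\Sp(4,\A_f)$, and by Proposition 4.3 it consists of forms with no singular Fourier coefficients. So it lies in the space of cusp forms. That space is a direct sum of irreducible representations $\sigma_f$ such that $\sigma_\infty\otimes\sigma_f$ is cuspidal automorphic. Project $F_\ell$ to a summand on which it is non-zero. Fixing a suitable vector and a suitable linear form away from $p$ gives the local map. \qed

\medskip

{\it In the next three sections $\sigma$ is a representation as in Proposition 5.2.}

\section{Local parameters}

Fix a prime $p$, with inertia group $I_p$, and put $K_p=K\otimes\Q_p$. Langlands parameters of $\Sp(4,\Q_p)$ and $\Or(V_p)$ will be viewed as orthogonal representations of $W_{\Q_p}\times\SL(2,\C)$, of dimensions $5$ and $4$. Let $S_3$ be the irreducible $3$-dimensional representation of the factor $\SL(2,\C)$. The {\it infinitesimal character} of a parameter is its pull-back along $w\mapsto(w,{\rm diag}(|w|^{1/2},|w|^{-1/2}))$. It depends only on the supercuspidal support of the representation, and it determines the restriction of the parameter to $I_p$.

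Write $\sigma_p\otimes\Theta$ for the maximal $\sigma_p$-isotypic quotient of $\Sc(V_p^2)$. By Proposition 5.2, the $\Or(V_p)$-module $\Theta$ has a non-zero $U_p$-fixed vector. We use three known facts.

\medskip
\noindent(6.1) \, $\Theta$ has finite length and a unique irreducible quotient $\pi$ (Howe duality, [GT]).

\smallskip
\noindent(6.2) \, The parameters satisfy $\phi_{\sigma_p}\otimes\chi_p\simeq\phi_\pi\oplus1$ ([GI], Appendix C; [AG1], section 4).

\smallskip
\noindent(6.3) \, If $\sigma_p$ is tempered, so is every irreducible subquotient of $\Theta$ ([AG2], section 5).

\begin{stmt}{Lemma 6.4}
Put $\phi=\phi_{\sigma_p}\otimes\chi_p$.
\begin{enumerate}
\item[(i)] $\phi$ contains the trivial character, and $\phi|_{I_p}\simeq1^{\oplus4}\oplus\chi_p|_{I_p}$.
\item[(ii)] If $\sigma_p$ is tempered and $\phi$ contains $S_3$, then $p$ divides $N$.
\end{enumerate}
\end{stmt}

{\it Proof}. \, A representation of $\SO(V_p)$ of finite length is the direct sum of its parts with given supercuspidal support. Grouping together the supports conjugate under $\Or(V_p)$, we get a decomposition of the $\Or(V_p)$-module $\Theta$. By (6.1) it has only one term. Hence all the irreducible $\SO(V_p)$-subquotients of $\Theta$ have the same support, up to $\Or(V_p)$. Let $\pi_0$ be one of them with a non-zero $U_p$-fixed vector.

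As $\fn$ is square-free, $U_p$ contains an Iwahori subgroup. So $\pi_0$ is a constituent of a principal series, induced from a character of the diagonal torus of $G(\Q_p)$ which is trivial on $\Q_p^\ast$ and on the matrices with unit entries. The element ${\rm diag}(a,d)$ multiplies the entries $x_{11}$ and $x_{12}$ of $x\in V_p$ by $a'/d\in\Q_p^\ast$ and by $d'/d$. The character is therefore of the form
$$
{\rm diag}(a,d)\,\mapsto\,\gamma(a'/d)\,\nu(d),
$$
where $\gamma$ is an unramified character of $\Q_p^\ast$, and $\nu$ is an unramified character of $K_p^\ast$ trivial on $\Q_p^\ast$. It follows that the infinitesimal character of $\phi_\pi$ is
$$
\gamma\oplus\gamma^{-1}\oplus\Ind_{K_p}^{\Q_p}(\nu).\leqno(6.5)
$$
Its restriction to $I_p$ is $1^{\oplus3}\oplus\chi_p|_{I_p}$, whether $p$ is split, inert or ramified. Now (i) follows from (6.2).

In case (ii) we get $\phi_\pi=S_3\oplus\chi_p$, because $\det\phi_\pi=\chi_p$. Comparing with (6.5), we find that $\gamma=|\cdot|$ and $\nu=1$, up to the Weyl group. So $\pi_0$ has the same support as the trivial representation. The constituents of its restriction to $\prod_{\fp|p}\SL(2,K_\fp)$ are thus tensor products of trivial and Steinberg representations. By (6.3), $\pi_0$ is tempered, so every factor is Steinberg. If some $\fp|p$ did not divide $\fn$, then $U_p$ would contain a maximal compact subgroup of $\SL(2,K_\fp)$. But such a subgroup fixes no non-zero vector in the Steinberg representation. \qed

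\section{Incoherence and the absence of poles}

Let $S$ be a finite set of places containing $\infty$ and the primes where $\sigma$ or $\chi$ is ramified. Let $L^S(s,\sigma\otimes\chi)$ be the incomplete standard $L$-function, of degree $5$, twisted by $\chi$.

\begin{stmt}{Theorem 7.1}
{\rm ([KRS]; [KR], Theorem 7.2.5)} If $L^S(s,\sigma\otimes\chi)$ has a pole at $s_0\in\{1,2\}$, then $\sigma$ has a non-zero global theta lift to $\Or(W)$, for some quadratic space $W$ over $\Q$ of dimension $6-2s_0$ and character $\chi$.
\end{stmt}

We also need the {\it conservation relation} ([SZ]). For an irreducible representation of $\Sp(2n,\Q_v)$, the dimensions of its first occurrences in two distinct even Witt towers with the same character add up to at least $4n+4$. For $n=2$ this gives:

\medskip
\noindent(7.2) \, No irreducible representation of $\Sp(4,\Q_v)$ is a quotient of the Weil representations of two non-isometric quaternary spaces with the same character.

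\begin{stmt}{Proposition 7.3}
$L^S(s,\sigma\otimes\chi)$ has no pole at $s=1$ or $s=2$.
\end{stmt}

{\it Proof}. \, Suppose it has one, and take $W$ as in Theorem 7.1. After replacing $W$ by its negative if necessary, each $\sigma_v$ is a quotient of the Weil representation of $W_v$. This persists when a hyperbolic plane is added, so we may assume that $\dim W=4$. By Proposition 5.2 and (7.2), $W_p\simeq V_p$ for every prime $p$. Since $\sigma_\infty$ is a lift from $\Or(4,0)$, (7.2) also shows that $W_\R$ is positive definite. But the real spaces of signatures $(4,0)$ and $(2,2)$ have opposite Hasse invariants. So $V$ and $W$ cannot both satisfy the product formula. \qed

\section{The global parameter}

By [Ar], $\sigma$ has a parameter
$$
\psi=\boxplus_i\,\pi_i[d_i],\qquad\sum_in_id_i=5,\leqno(8.1)
$$
of trivial determinant. Here $\pi_i$ is a self-dual unitary cuspidal representation of $\GL(n_i,\A)$, orthogonal if $d_i$ is odd and symplectic if $d_i$ is even. Each $\sigma_v$ lies in the packet of $\psi_v$. It therefore has the same infinitesimal character as $\psi_v$; at the finite places this is a theorem of Moeglin ([Moe], section 4). Moreover, if $\psi_p$ is tempered, then $\sigma_p$ is tempered with parameter $\psi_p$.

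Put $\Psi=\psi\otimes\chi$, so that $L^S(s,\sigma\otimes\chi)=L^S(s,\Psi)$. Part (i) of Lemma 6.4 gives
$$
\Psi_p|_{I_p}\simeq1^{\oplus4}\oplus\chi_p|_{I_p}\quad\hbox{for every $p$},\leqno(8.2)
$$
and
$$
\hbox{$1$ is a Satake eigenvalue of $\Psi_p$ for every $p\notin S$}.\leqno(8.3)
$$

\begin{stmt}{Lemma 8.4}
All the $d_i$ are equal to $1$, and the trivial character is not a summand of $\Psi$.
\end{stmt}

{\it Proof}. \, If some $d_i>1$, then $\Psi$ has one of the forms
$$
\chi[5],\qquad\eta[3]\boxplus\rho,\qquad\tau[2]\boxplus\chi,
$$
where $\eta^2=1$, $\rho$ is a sum of unitary cuspidal representations of total degree $2$, and $\tau$ is unitary cuspidal on $\GL(2)$.

By (8.2), a ramified character occurs at most once in $\Psi_p|_{I_p}$. This excludes the first form. In the second it makes $\eta$ unramified at every prime, hence trivial. Then
$$
L^S(s,\Psi)=\zeta^S(s-1)\zeta^S(s)\zeta^S(s+1)L^S(s,\rho)
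$$
has a pole at $s=2$, contrary to Proposition 7.3. For the third form, take $p\notin S$ inert in $K$. The Satake eigenvalues of $\Psi_p$ are $-1$ and the $p^{\pm1/2}\alpha$, where $\alpha$ runs over those of $\tau_p$. Since $p^{-1/2}<|\alpha|<p^{1/2}$, this contradicts (8.3).

Finally, the $L$-functions of the cuspidal summands do not vanish at $s=1$. So a trivial summand would give a pole of $L^S(s,\Psi)$ there, again contrary to Proposition 7.3. \qed

\begin{stmt}{Lemma 8.5}
$\psi$ and $\Psi$ have a cuspidal summand in common.
\end{stmt}

{\it Proof}. \, Let $p\notin S$ be inert in $K$. By (8.3), the Satake class of $\psi_p$ in $\SO(5,\C)$ has the eigenvalue $-1$. So its eigenvalues are $1,-1,-1,a,a^{-1}$ for some $a$. Those of $1\oplus\psi_p\oplus\Lambda^2\psi_p$ are then
$$
\pm1\ \hbox{(four times each)},\qquad\pm a,\ \pm a^{-1}\ \hbox{(twice each)}.
$$
This collection is stable under multiplication by $\chi(p)=-1$. At a split prime $\chi(p)=1$, so we obtain
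$$
\zeta^S(s)\,L^S(s,\psi)\,L^S(s,\Lambda^2\psi)\,=\,L^S(s,\chi)\,L^S(s,\Psi)\,L^S(s,\Lambda^2\psi\otimes\chi).\leqno(8.6)
$$

By Shahidi ([Sh1], [Sh2]), the incomplete Rankin--Selberg, twisted exterior square and twisted symmetric square $L$-functions of unitary cuspidal representations are meromorphic and do not vanish at $s=1$. The same then holds for the sum $\psi$. So the left side of (8.6) has a pole at $s=1$. On the right, $L^S(s,\chi)$ is holomorphic there, and so is $L^S(s,\Psi)$ by Lemma 8.4. Hence $L^S(s,\Lambda^2\psi\otimes\chi)$ has a pole, and so does
$$
L^S(s,\psi\times\Psi)=L^S(s,\Lambda^2\psi\otimes\chi)\,L^S(s,{\rm Sym}^2\psi\otimes\chi).
$$
As the summands are self-dual, the Lemma follows from the theorem of Jacquet and Shalika ([JS]). \qed

\begin{stmt}{Proposition 8.7}
The narrow class number of $K$ exceeds $1$, and there is a newform of weight $2$, trivial character and level dividing $N$.
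\end{stmt}

{\it Proof}. \, Let $R$ be the sum of the cuspidal summands common to $\psi$ and $\Psi$, and write $\Psi=R\boxplus A$. Then $R\ne0$ and $R\otimes\chi\simeq R$. For $p|D$, the representation $R_p|_{I_p}$ is contained in $1^{\oplus4}\oplus\chi_p|_{I_p}$ and is stable under twisting by the non-trivial character $\chi_p|_{I_p}$. So it equals $1\oplus\chi_p|_{I_p}$. Thus $R$ has degree $2$, $A$ has degree $3$, and by (8.2),
$$
A_p|_{I_p}\ \hbox{is trivial for every prime $p$}.\leqno(8.8)
$$

Being stable under the twist by $\chi$, $R$ is induced from a unitary idele class character $\mu$ of $K$. This is [LL] if $R$ is cuspidal, and is clear if $R=\eta\boxplus\eta\chi$. By (8.2), $\mu$ is unramified at every finite place. Since $K$ is real, $R_\infty$ is a sum of two unitary characters of $\R^\ast$. Their exponents are purely imaginary, and so they are zero by (5.1). Hence $\mu$ is a character of the narrow class group. It is non-trivial, for otherwise $R=1\boxplus\chi$, against Lemma 8.4. This proves the first assertion. We also see that the infinitesimal character of $A_\infty$ is $\{1,0,-1\}$.

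By (8.8), a summand of $A$ of degree $1$ would be a character of order at most $2$ unramified at every prime. It would thus be trivial, which Lemma 8.4 forbids. So $A$ is cuspidal on $\GL(3)$. It is self-dual, and its central character is trivial for the same reason. By [Ra], $A$ is the adjoint lift of a cuspidal representation $f$ of $\GL(2,\A)$.

Again by (8.8), each $I_p$ acts by scalars in the parameter of $f_p$. After twisting $f$ by a Dirichlet character and a power of the norm, we may assume that every $I_p$ acts trivially and that the central character is trivial. Each $f_p$ is now either unramified or an unramified twist of the Steinberg representation. The component $f_\infty$ is generic and unitary with infinitesimal character $\{\pm1/2\}$, so it is the discrete series of weight $2$. Thus $f$ is a newform of weight $2$, trivial character and square-free level $M$.

Let $p$ divide $M$. Then $A_p=S_3$, while $R_p$ is tempered because $\mu$ has finite order. So $\psi_p$ is tempered, and $\sigma_p$ is tempered with $\phi_{\sigma_p}\otimes\chi_p=R_p\oplus S_3$. Part (ii) of Lemma 6.4 shows that $p|N$. Hence $M|N$. \qed

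\section{Proofs of the theorems}

{\it Proof of Theorem A}. \, The conclusion of Proposition 8.7 contradicts (H). So no $\sigma$ as in Proposition 5.2 exists, and every closed biquadratic point of $X$ has class zero in $\Ch^2(X)$. By Lemma 4.1 its class in $\Ch^2(X^\ast)$ is a multiple of $o$. By (1.3) the same holds in $\Ch^2(Y)$ for any closed point $P$ above it, and the multiple is $\deg(P)$. The remarks following (1.2) finish the proof. \qed

\medskip

{\it Proof of Theorem B}. \, (i) Let $\Sigma\subset Y(\Qb)$ be the set of points above the cusps and the biquadratic points. It is stable under ${\rm Gal}(\Qb/\Q)$. If a class defined over $\Q$ is represented by a cycle supported on $\Sigma$, we can average that cycle over its conjugates. By Theorem A the class is then a multiple of $o$.

The elliptic points of $X$ have order $2,3,4$ or $6$, since order $5$ is excluded. Each is thus fixed by an element of order $2$ or $3$ of $\Gamma/\{\pm1\}$, and so is biquadratic. Hence the exceptional curves of $Y\to X^\ast$, which are rational, have all their algebraic points in $\Sigma$. By the localization sequence, it suffices to represent the restrictions of our classes to the complement of these curves by cycles supported on biquadratic points.

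On that complement $c_2(Y)$ restricts to $4\omega_1\omega_2$, which is zero. For $D_1\cdot D_2$ we pass to a neat cover. Theorem 4.2 and Proposition 4.3 reduce us to the product of two modular curves $B_1$ and $B_2$. The normalization of $B_1$ is immersed in the surface. The pull-back of $B_2$ to it is a sum of points at which two distinct branches meet, plus the class of the normal bundle if $B_1=B_2$. That class is a multiple of the Hodge class, hence torsion. At a point on two distinct branches, $z^\perp$ contains two independent rational vectors, and the point is biquadratic by Lemma 2.3.

\smallskip

(ii) We claim that $J_0(M)(\Q)\otimes\Q$ is spanned by $\Q$-rational divisors supported on cusps and CM points. The Hecke operators and degeneracy maps preserve such divisors, so it is enough to treat the factor $A_h$ attached to a newform $h$, at its own level. If $h$ has analytic rank $0$, then $A_h(\Q)$ is finite ([KL]). If it has analytic rank $1$, choose by [Wa] an imaginary quadratic field in which the primes dividing $2M$ split, and for which the twisted central value of $h$ is non-zero. The trace to $\Q$ of the corresponding Heegner point has infinite order ([GZ]), and it generates $A_h(\Q)\otimes\Q$ over the Hecke algebra ([KL]). This proves the claim.

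So every closed point of $X_0(M)$ is $\Q$-linearly equivalent to a combination of cusps and closed CM points. The map $j$ sends these to cusps and closed biquadratic points. Now apply Theorem A and (1.3). \qed

\medskip

\noindent{\bf Remark 9.1}: \, Three cases of Conjecture 1.1 for CM points are not reached by this method. Points with complex multiplication by a quartic field which is not biquadratic lie on no special curve, and do not appear in the generating series. The special cycles see only sums over Galois orbits, so the difference of two conjugate biquadratic points is not covered. Finally, when (H) fails or the level is not square-free, the argument does not exclude the parameters $\Psi=\Ind_K^\Q(\mu)\boxplus{\rm Ad}(f)$. They satisfy (8.3) even when their $L$-functions have no pole. {\it Is there a geometric reason why they cannot occur in the Chow group?}

\addcontentsline{toc}{section}{Bibliography}
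\section*{Bibliography}

\begin{description}
\item[{[Ar]}] J.~Arthur, {\it The endoscopic classification of representations}, AMS Colloquium Publications {\bf 61} (2013).
\item[{[AG1]}] H.~Atobe and W.T.~Gan, On the local Langlands correspondence and Arthur conjecture for even orthogonal groups, Represent. Theory {\bf 21} (2017).
\item[{[AG2]}] H.~Atobe and W.T.~Gan, Local theta correspondence of tempered representations and Langlands parameters, Invent. Math. {\bf 210} (2017).
\item[{[AGIKMS]}] H.~Atobe, W.T.~Gan, A.~Ichino, T.~Kaletha, A.~M\'inguez and S.W.~Shin, Local intertwining relations and co-tempered $A$-parameters of classical groups, arXiv:2410.13504.
\item[{[BV]}] A.~Beauville and C.~Voisin, On the Chow ring of a K3 surface, J. Algebraic Geom. {\bf 13} (2004).
\item[{[Be]}] A.~Beilinson, Height pairing between algebraic cycles, Lecture Notes in Math. {\bf 1289}, Springer (1987).
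\item[{[Bl]}] S.~Bloch, Algebraic cycles and values of $L$-functions, J. Reine Angew. Math. {\bf 350} (1984).
\item[{[Bo]}] R.~Borcherds, The Gross--Kohnen--Zagier theorem in higher dimensions, Duke Math. J. {\bf 97} (1999).
\item[{[BR]}] J.H.~Bruinier and M.~Westerholt-Raum, Kudla's modularity conjecture and formal Fourier--Jacobi series, Forum Math. Pi {\bf 3} (2015).
\item[{[GI]}] W.T.~Gan and A.~Ichino, Formal degrees and local theta correspondence, Invent. Math. {\bf 195} (2014).
\item[{[GT]}] W.T.~Gan and S.~Takeda, A proof of the Howe duality conjecture, J. Amer. Math. Soc. {\bf 29} (2016).
\item[{[GL]}] E.~Gazaki and J.~Love, Hyperelliptic curves mapping to abelian varieties and applications to Beilinson's conjecture for zero-cycles, arXiv:2309.06361.
\item[{[vdG1]}] G.~van der Geer, {\it Hilbert modular surfaces}, Springer (1988).
\item[{[vdG2]}] G.~van der Geer, Cycles on the moduli space of abelian varieties, in {\it Moduli of curves and abelian varieties}, Vieweg (1999).
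\item[{[GKZ]}] B.~Gross, W.~Kohnen and D.~Zagier, Heegner points and derivatives of $L$-series II, Math. Ann. {\bf 278} (1987).
\item[{[GZ]}] B.~Gross and D.~Zagier, Heegner points and derivatives of $L$-series, Invent. Math. {\bf 84} (1986).
\item[{[HLR]}] G.~Harder, R.P.~Langlands and M.~Rapoport, Algebraische Zyklen auf Hilbert-Blumenthal-Fl\"achen, J. Reine Angew. Math. {\bf 366} (1986).
\item[{[HZ]}] F.~Hirzebruch and D.~Zagier, Intersection numbers of curves on Hilbert modular surfaces and modular forms of Nebentypus, Invent. Math. {\bf 36} (1976).
\item[{[HM]}] B.~Howard and K.~Madapusi, Kudla's modularity conjecture on integral models of orthogonal Shimura varieties, arXiv:2211.05108.
\item[{[JS]}] H.~Jacquet and J.~Shalika, On Euler products and the classification of automorphic representations I, II, Amer. J. Math. {\bf 103} (1981).
\item[{[KV]}] M.~Kashiwara and M.~Vergne, On the Segal--Shale--Weil representations and harmonic polynomials, Invent. Math. {\bf 44} (1978).
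\item[{[KL]}] V.~Kolyvagin and D.~Logachev, Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties, Leningrad Math. J. {\bf 1} (1990).
\item[{[Ku1]}] S.~Kudla, Algebraic cycles on Shimura varieties of orthogonal type, Duke Math. J. {\bf 86} (1997).
\item[{[Ku2]}] S.~Kudla, Central derivatives of Eisenstein series and height pairings, Ann. of Math. {\bf 146} (1997).
\item[{[KR]}] S.~Kudla and S.~Rallis, A regularized Siegel--Weil formula: the first term identity, Ann. of Math. {\bf 140} (1994).
\item[{[KRS]}] S.~Kudla, S.~Rallis and D.~Soudry, On the degree $5$ $L$-function for Sp$(2)$, Invent. Math. {\bf 107} (1992).
\item[{[LL]}] J.-P.~Labesse and R.P.~Langlands, $L$-indistinguishability for SL$(2)$, Canad. J. Math. {\bf 31} (1979).
\item[{[Lo]}] J.~Love, Rational equivalences on products of elliptic curves in a family, arXiv:2003.02494.
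\item[{[Moe]}] C.~Moeglin, Comparaison des param\`etres de Langlands et des exposants \`a l'int\'erieur d'un paquet de Langlands, J. Lie Theory {\bf 19} (2009).
\item[{[Mu]}] D.~Mumford, Rational equivalence of $0$-cycles on surfaces, J. Math. Kyoto Univ. {\bf 9} (1969).
\item[{[QZ]}] C.~Qiu and W.~Zhang, Vanishing results in Chow groups for the modified diagonal cycles, Tunis. J. Math. {\bf 6} (2024).
\item[{[Ra]}] D.~Ramakrishnan, An exercise concerning the selfdual cusp forms on GL$(3)$, Indian J. Pure Appl. Math. {\bf 45} (2014).
\item[{[Ro]}] A.A.~Roitman, The torsion of the group of $0$-cycles modulo rational equivalence, Ann. of Math. {\bf 111} (1980).
\item[{[Sh1]}] F.~Shahidi, On certain $L$-functions, Amer. J. Math. {\bf 103} (1981).
\item[{[Sh2]}] F.~Shahidi, On non-vanishing of twisted symmetric and exterior square $L$-functions for GL$(n)$, Pacific J. Math. {\bf 181} (1997).
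\item[{[SZ]}] B.~Sun and C.-B.~Zhu, Conservation relations for local theta correspondence, J. Amer. Math. Soc. {\bf 28} (2015).
\item[{[Wa]}] J.-L.~Waldspurger, Correspondances de Shimura et quaternions, Forum Math. {\bf 3} (1991).
\item[{[YZZ]}] X.~Yuan, S.~Zhang and W.~Zhang, The Gross--Kohnen--Zagier theorem over totally real fields, Compositio Math. {\bf 145} (2009).
\item[{[Zh]}] W.~Zhang, {\it Modularity of generating functions of special cycles on Shimura varieties}, thesis, Columbia University (2009).
\end{description}

\end{document}
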